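\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Gm{{\mathbb G}_m}
\def\Qb{\overline{\mathbb Q}}
\def\sA{\mathcal A}
\def\sB{\mathcal B}
\def\sF{\mathcal F}
\def\sG{\mathcal G}
\def\sH{\mathcal H}
\def\sL{\mathcal L}
\def\sM{\mathcal M}
\def\sN{\mathcal N}
\def\sS{\mathcal S}
\def\ve{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Mellin transforms of algebraic functions at rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

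\section{Introduction}

The numbers studied in this paper come from a simple construction. Start with an algebraic function, for instance $(1-t)^{\alpha-1}$ with a positive rational $\alpha$, and form its Mellin transform between two algebraic points. In this example we get Euler's beta function
\[
B(s,\alpha)=\int_0^1 t^{s-1}(1-t)^{\alpha-1}dt .
\]
Schneider~\cite{Sch} proved that its value at a rational $s$ is transcendental if none of $s,\alpha,s+\alpha$ is an integer. Wolfart and W\"ustholz~\cite{WW} found all linear relations over $\Qb$ among such values. Now let $\phi$ be any function algebraic over $\Qb(t)$ and put
\begin{equation}\label{mellin}
\Gamma(s)=\int_a^b t^{s-1}\phi(t)\,dt,\qquad a,b\in\Qb\cup\{\infty\}.
\end{equation}
These are complete or incomplete generalized gamma functions, cf.~\cite{LS,BV}. Examples are incomplete beta functions, Lerch's series $\sum c^n/(n+s)$, and Euler's integrals for the functions of Gauss and Lauricella with algebraic arguments and parameters linear in $s$. The problem is to decide when the values of such functions at a rational point are transcendental, and when they are linearly independent over $\Qb$.

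For one given $s$ the values are periods of a curve. W\"ustholz's theory~\cite{HW} reduces the problem to questions about endomorphisms of its Jacobian and relations between points, and there is an algorithm which answers them~\cite{SOW}. But the curve changes with $s$, and its genus usually grows with the denominator. For the beta function one meets Fermat curves, whose Jacobians have complex multiplication and can be analysed combinatorially~\cite{KR}. Beyond this there are results for special classes, such as Zarhin's theorems on the curves $y^p=f(x)$ when $f$ has a large Galois group~\cite{Za}, and those of Murty and Saradha on the digamma function~\cite{MS}. Wolfart's theory of hypergeometric values~\cite{Wo} goes in another direction, as it fixes the parameters and moves the argument. We know of no earlier result which treats all $\phi$ as $s$ varies.

We solve the problem for every algebraic integrand and all rational $s$ outside finitely many classes modulo $\Z$. The answer has the shape of the Siegel--Shidlovskii theorem for $E$-functions, see~\cite{Be}: \emph{the values are linearly dependent only if the functions are}, where a relation between functions may involve $s$ and exponentials $c^s$ with algebraic $c$. This is Theorem~\ref{main}, the main result of the paper. We say nothing about the finitely many exceptional classes.

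Section~\ref{sec:results} contains the statements. In Section~\ref{sec:hodge} we show that the shift $s\mapsto s+1$ moves the Hodge filtration so much that only scalars preserve all its positions. In Section~\ref{sec:modp} we pass to a single rational $s$. Frobenius replaces $s$ by $ps$, and the position of the Hodge filtration at $p^ns$ is governed by the digits of the real number $s$ in base $p$. After a Galois conjugation we can prescribe the first few digits as we like. The interplay of Frobenius with shifts of exponents is familiar from Dwork~\cite{Dw}, the use of liftings modulo $p^2$ in finiteness problems from Raynaud~\cite{Ra}, and the special role of the substitutions $t\mapsto ct$ from Katz~\cite{Ka}.

One calculation explains both provisos in the answer. The substitution $t=x(1-x)$ gives
\[
B(s,s)=2\int_0^{1/4}t^{s-1}(1-4t)^{-1/2}dt=2^{1-2s}B(s,\tfrac12),
\]
so exponentials have to be allowed. At $s=\frac13$ this identity becomes a relation between the values of $B(s,\frac13)$ and $B(s,\frac12)$. These two functions are independent by Theorem~\ref{basic}, so small denominators have to be excluded.

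\section{Values at rational points}\label{sec:results}

We regard $\Qb$ as a subfield of $\C$. Let $X$ be a smooth connected projective curve over $\Qb$ and $t$ a non-constant rational function on it. Let $S$ be the set of zeros and poles of $t$, and put $X^*=X\setminus S$. A path in $X^*$ will always carry a branch of $\log t$. For a rational differential $\omega$ over $\Qb$ and a path $\gamma$ which has algebraic endpoints and avoids the poles of $\omega$, consider the entire function
\begin{equation}\label{gamma}
\Gamma(s)=\int_\gamma t^s\omega .
\end{equation}
Let $\E$ be the field generated over $\Qb(s)$ by the functions $e^{\lambda s}$ with $e^\lambda\in\Qb$. Let $\sG$ be the $\E$-span of the functions~\eqref{gamma} for all $X,t,\omega,\gamma$. It contains $1$ and $\pi$: integrate $t^{s-1}dt$ along a segment and $t^sdt/(t-1)$ around $1$. An integral starting at a point $P\in S$ becomes an integral along a loop after multiplication by $e^{2\pi i s\ord_Pt}-1$. Hence $\sG$ contains all convergent integrals~\eqref{mellin}.

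We say that a statement holds \emph{for almost all rational $s$} if it holds whenever the denominator of $s$ exceeds a bound which depends only on the data in the statement.

\begin{theorem}\label{main}
Let $\Gamma_1,\dots,\Gamma_n\in\sG$ be linearly independent over $\E$. Then for almost all rational $s$ the numbers $\Gamma_1(s),\dots,\Gamma_n(s)$ are finite and linearly independent over $\Qb$. In particular, a function~\eqref{mellin} either belongs to $\E$ or takes transcendental values at almost all rational $s$.
\end{theorem}

The next lemma shows that the hypothesis is also necessary.

\begin{lemma}\label{elementary}
A non-zero element of $\E$ takes non-zero algebraic values at almost all rational $s$.
\end{lemma}

\begin{proof}
It is enough to treat a polynomial in $s$ and the $e^{\lambda s}$. After rescaling $s$ we can write it as a Laurent polynomial in $e^{2\pi is},e^{\lambda_1s},\dots,e^{\lambda_rs}$ with coefficients in $k[s]$, where $k$ is a number field and the $e^{\lambda_j}\in k$ are multiplicatively independent. Let $s$ have denominator $N$. By Kummer theory, the $e^{\lambda_js}$ generate an extension of $k(\mu_N)$ of degree at least $N^r/C$, with $C$ independent of $N$, see~\cite{PS}. If we adjoin the $r+1$ exponentials to $k$ one at a time, the degree of each step therefore tends to infinity with $N$. For large $N$ the monomials which occur are linearly independent over $k$, and their coefficients do not vanish.
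\end{proof}

Theorem~\ref{main} follows from two explicit statements. Suppose that $t\colon X\to\P^1$ is Galois with group $G$. A primitive idempotent $\ve\in\Qb[G]$ cuts out of $t_*\mathcal O_X$ an irreducible connection $V$ with finite monodromy. We call $V$ and $\ve$ \emph{ramified} if $V$ has non-trivial local monodromy at some point of $\Gm$. Otherwise $V$ is generated by a function $t^\alpha$, $\alpha\in\Q$. We write $[c]^*V$ for the pull-back under $t\mapsto ct$.

Let $D\subset X^*$ be a finite union of fibres of $t$, and let $\Omega_D$ be the space of differentials whose poles on $X^*$ are simple and lie in $D$. We regularize integrals of $t^s\omega$, $\omega\in\Omega_D$, along paths which meet $D$ exactly in their endpoints. At an endpoint $P$ there is a unique $\rho\in\E$ such that $t^s\omega-\rho\,d\log(1-t/t(P))$ is regular. We subtract $\rho\log(1-t/t(P))$ from the primitive before evaluating it at $P$. The choice of the logarithm matters only modulo $\E\pi$.

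Put $\nabla=d+s\,dt/t$ and
\[
\sH(D)=\operatorname{coker}\bigl(\nabla\colon \mathcal O(X^*\setminus D)\otimes\Qb(s)\to\Omega^1(X^*\setminus D)\otimes\Qb(s)\bigr).
\]
This finite-dimensional space is spanned by $\Omega_D$. We write $\sH=\sH(\emptyset)$. For $D\neq\emptyset$ put $\sB=H_1(\tilde X,\tilde D;\Qb)$, where $\tilde X=\{(x,\lambda):e^\lambda=t(x)\}$ and $\tilde D$ is the preimage of $D$. Since $X^*$ retracts onto a graph with vertex set $D$, this is a free module of finite rank over $\Qb[z^{\pm1}]$. Here $z$ is the deck transformation, which multiplies integrals by $e^{2\pi is}$. Modulo $\E+\E\pi$, the regularized integral depends only on the classes of the form in $\sH(D)$ and of the path in $\sB$. We let $\Qb[G]$ act on paths by the transpose of its action on forms.

\begin{theorem}\label{basic}
Let $\ve_1,\dots,\ve_h$ be ramified idempotents whose connections satisfy
\begin{equation}\label{distinct}
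[c]^*V_i\cong V_j\quad\text{only if}\quad i=j \text{ and } c=1.
\end{equation}
For each $i$ choose forms $\omega_{ij}\in\ve_i\Omega_D$ which are linearly independent in $\sH(D)$, and paths $\gamma_{i\nu}$ whose projections to $\ve_i\sB$ are linearly independent over $\Qb[z^{\pm1}]$. Then for almost all rational $s$ the numbers $\int_{\gamma_{i\nu}}t^s\omega_{ij}$ are linearly independent over $\Qb$ modulo the space $\sL$ spanned by $1$ and all logarithms of algebraic numbers.
\end{theorem}

Unramified connections lead to Lerch's function $\Phi(c,x)=\sum_{n\ge0}c^n/(n+x)$. For $c\ne0,1$ we take any branch of its analytic continuation, and we put $\Phi(1,x)=\lim_{c\to1^-}(\Phi(c,x)+\log(1-c))$.

\begin{theorem}\label{lerch}
Let $(c_\nu,\alpha_\nu)$, $1\le\nu\le r$, be distinct pairs with $c_\nu\in\Qb^\times$ and $\alpha_\nu\in\Q\cap[0,1)$. For almost all rational $s$ the numbers $1$, $\pi$ and $\Phi(c_\nu,s+\alpha_\nu)$ lie in $\sL$ and are linearly independent over $\Qb$.
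\end{theorem}

These two theorems are proved in Section~\ref{sec:modp}.

\begin{proof}[Proof of Theorem~\ref{main}]
The $\Gamma_i$ involve finitely many integrals~\eqref{gamma}. Subtracting exact forms $d(t^sf)$, we may assume that all poles outside $S$ are simple. Replace every $t$ by $t^M$ and $s$ by $s/M$. For suitable $M$, no quotient of two distinct critical values in $\Gm$ of our functions is a root of unity. Now lift all forms and paths to the Galois closure $X\to\P^1$ of the compositum, which has the same critical values. If $V$ is ramified and $[c]^*V\cong V$, then multiplication by $c$ permutes the ramification points of $V$ in $\Gm$, and hence $c=1$.

Decompose the forms into isotypic components. Let $\sG(V)$ be the $\E$-span of $1,\pi$ and the regularized integrals of all $V$-isotypic forms in $\Omega_D$, for all $D$. Such forms descend to the smallest Galois cover trivializing $V$, so $\sG(V)$ does not depend on $X$. They are combinations of $G$-translates of forms in $\ve\Omega_D$, so one idempotent for each $V$ is enough. Replacing $t$ by $ct$ multiplies integrals by $c^s$, so $\sG([c]^*V)=\sG(V)$. We may thus keep only a set of ramified connections satisfying~\eqref{distinct}.

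For unramified $V$, partial fractions and rescaling of $t$ reduce the integrands to $t^{s+\alpha-1}dt$ and $t^{s+\alpha-1}dt/(1-t)$. A primitive of the latter is $t^{s+\alpha}\Phi(t,s+\alpha)$.

Take $D$ large and choose maximal families of forms and paths in Theorem~\ref{basic}. Each $\Gamma_i$ is then an $\E$-linear combination of the functions listed in Theorems~\ref{basic} and~\ref{lerch}. By those theorems, the values of the combined list are linearly independent for almost all $s$. The matrix of coefficients has rank $n$ over $\E$. By Lemma~\ref{elementary}, for almost all $s$ its value is an algebraic matrix of rank $n$.
\end{proof}

We close this section with a special case which concerns values of Lauricella's function $F_D$.

\begin{corollary}
Let $f$ be a squarefree polynomial of degree $d\geq1$ with real algebraic coefficients, which is not a polynomial in $t^e$ for any $e>1$. Let $0<c_1<\dots<c_n$ be algebraic, with $f>0$ on $[0,c_n)$, and let $\alpha>-1$ be rational and not an integer. For almost all rational $s>0$ the numbers $1$, $\pi$ and
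\[
\int_0^{c_\nu}t^{s+j-1}f(t)^\alpha\,dt,\qquad 0\le j<d,\quad 1\le\nu\le n,
\]
are linearly independent over $\Qb$.
\end{corollary}

\begin{proof}
We apply Theorem~\ref{basic} to the connection generated by $f^\alpha$, replacing the segments by loops around $0$. Condition~\eqref{distinct} holds because no $c\ne1$ permutes the roots of $f$. Suppose that $Pf^\alpha dt/t$ is $\nabla$-exact, where $0\ne P\in\Qb(s)[t]$. Its primitive is $gf^{\alpha+1}$ with a Laurent polynomial $g$, so $P=(tg'+sg)f+(\alpha+1)tgf'$. The extreme exponents of $P$ then differ by at least $d$. Thus the $d$ forms are independent. A relation between the paths would give, for some $s>0$, a non-zero step function orthogonal to $t^{s+j-1}f^\alpha$ for all $j\ge0$. This contradicts the Weierstrass approximation theorem.
\end{proof}

\section{The functional equation and the Hodge filtration}\label{sec:hodge}

In this section $s$ is a variable, $X\to\P^1$ is Galois and $D$ may be empty. The functional equations of the integrals~\eqref{gamma} are encoded by the operator
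\[
(\tau\omega)(s)=t\,\omega(s+1)
\]
on $\sH(D)$. It is semilinear with respect to $s\mapsto s+1$.

\begin{lemma}\label{simple}
Let $\ve,\ve'$ be ramified, with connections $V,V'$.
\begin{enumerate}
\item[(a)] The space $\ve\sH$ is non-zero and lies in every non-zero $\tau$-stable subspace of $\ve\sH(D)$.
\item[(b)] Let $e\colon\ve\sH\to\ve'\sH$ be a non-zero $\Qb(s)$-linear map with $\tau e\tau^{-1}=ce$, $c\in\Qb^\times$. Then $V'\cong[c^{\pm1}]^*V$. If $\ve=\ve'$ and $c=1$, then $e\in\Qb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\sM(D)$ and $\sM$ like $\ve\sH(D)$ and $\ve\sH$, but with $\Qb[s]$ in place of $\Qb(s)$. They are $\mathcal D$-modules on $\Gm$, where $t$ acts as $\tau$ and $t\partial_t$ as $-s$, see~\cite{LS}. The module $\sM$ is the $\ve$-part of the direct image of $\mathcal O_{X^*}$ under a finite map. So it is the intermediate extension of $V$, which is simple, and $\sM(D)$ is its localization away from $t(D)$. If $\sM$ had $\Qb[s]$-torsion, it would be a quotient of some $\mathcal D/\mathcal D(t\partial_t-\alpha)$, and $V$ would be unramified.

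Clearing denominators in $t$ shows that every non-zero submodule of $\sM(D)$ contains $\sM$. In particular $\sM(D)$ has no $\Qb[s]$-torsion. Clearing denominators in $s$ shows that every non-zero $\mathcal D$-submodule of $\ve\sH(D)$ contains $\sM$. This proves (a). In (b), the map $e$ is an isomorphism of $\mathcal D$-modules after rescaling $t$, so it identifies their unique simple submodules. The last claim is Schur's lemma.
\end{proof}

Fix a positive integer $m$ divisible by $\ord_Pt$ for all $P\in S$. For $l\in\Z$ put $\Delta_l=\lfloor x\dv t\rfloor$, where $x$ is any real number with $l/m<x<(l+1)/m$. Let $H_l$ be the first hypercohomology of the complex
\begin{equation}\label{complex}
\nabla\colon\mathcal O(\Delta_l)[s]\longrightarrow\Omega^1(S+D+\Delta_l)[s].
\end{equation}
The divisors $\Delta_l$ and $-S-\Delta_l$ have negative degree. Hence there is no cohomology in other degrees, and we have an exact sequence
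\begin{equation}\label{hodge}
0\to F_l[s]\to H_l\to H^1(\mathcal O(\Delta_l))[s]\to0,\qquad F_l=H^0(\Omega^1(S+D+\Delta_l)).
\end{equation}
So $H_l$ is free and its formation commutes with specialization. If $w$ is a local parameter at $P\in S$, then
\begin{equation}\label{local}
\nabla w^n=(n+s\ord_Pt)\,w^n\,dw/w+\text{higher terms}.
\end{equation}
It follows that $H_l$ is a $\Qb[s]$-lattice in $\sH(D)$. We denote by $\sF_l$ the $\Qb(s)$-span of $F_l$. Clearly $\tau H_{l+m}=H_l$ and $\tau\sF_{l+m}=\sF_l$.

The complexes for $\Delta_{l-1}$ and $\Delta_l$ lie in the one for $\max(\Delta_{l-1},\Delta_l)=\lfloor\frac lm\dv t\rfloor$. By~\eqref{local}, both quotients have the form
\begin{equation}\label{quotient}
R[s]\xrightarrow{\ s-l/m\ }R[s]
\end{equation}
with a finite-dimensional space $R$. Thus $H_{l-1}$ and $H_l$ agree away from $s=l/m$.

\begin{proposition}\label{moving}
{\rm(a)} Let $D=\emptyset$ and assume~\eqref{distinct} for ramified $\ve_i,\ve_j$. Let $\sN_{ij}$ be the space of $\Qb(s)$-linear maps $\ve_i\sH\to\ve_j\sH$ which send $\ve_i\sF_l$ into $\ve_j\sF_l$ for all $l$. Then $\sN_{ii}=\Qb(s)$, and for $i\ne j$ at least one of $\sN_{ij},\sN_{ji}$ is zero.

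{\rm(b)} For any $D$ and any ramified $\ve$ we have $\bigcap_l\ve\sF_l=0$.
\end{proposition}

\begin{proof}
(a) Suppose that $i=j$, or that $\sN_{ij}$ and $\sN_{ji}$ are both non-zero. We replace $\sH$ by $\ve_i\sH$ or by $\ve_i\sH\oplus\ve_j\sH$ respectively, and do the same with all other spaces. Let $\sN$ be the algebra of endomorphisms preserving every $\sF_l$. It is normalized by $\tau$.

First, $\sN$ is semisimple. The images of the radical of $\sN_{ii}$ span a proper $\tau$-stable subspace of $\ve_i\sH$, so this radical vanishes by Lemma~\ref{simple}(a). If $e\in\sN_{ij}$ lies in the radical of $\sN$, we get $e\sN_{ji}=0$. The images of the elements of $\sN_{ji}$ span $\ve_i\sH$ by the same lemma, so $e=0$.

The trace form is therefore non-degenerate on $\sN$. Let $\delta_l\in\Qb[s]$ be its discriminant on the lattice $\Lambda_l=\{e\in\sN:eH_l\subset H_l\}$, and let $x\in\Qb$. As a function of $l$, the order $\ord_x\delta_l$ can change only once, namely at $l=mx$. On the other hand $\ord_x\delta_{l+nm}=\ord_{x-n}\delta_l$, which vanishes for large $|n|$. Hence all these orders vanish, and each $\Lambda_l$ is self-dual.

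Next we show that $\Lambda_{l-1}=\Lambda_l$. A non-zero section of $\mathcal O(\lfloor\pm\frac lm\dv t\rfloor)$ is a constant multiple of $t^{\mp l/m}$, so these spaces of sections have no ramified component. This has two consequences for the spaces $H^+,F^+$ attached to the divisor $\lfloor\frac lm\dv t\rfloor$. They satisfy~\eqref{hodge}. Moreover $F^+=F_{l-1}+F_l$, because the obstruction lies in $H^1(\Omega^1(S+\min(\Delta_{l-1},\Delta_l)))$, which is dual to $H^0(\mathcal O(\lfloor-\frac lm\dv t\rfloor))$.

Put $\sF^+=\sF_{l-1}+\sF_l$. For $n\in\{l-1,l\}$, formula~\eqref{quotient} and the vanishing of $H^1(\Omega^1(S+\Delta_n))$ give $H^+/H_n=F^+/F_n$, with $s$ acting as $l/m$. Therefore
\[
H_n+F^+[s]=H^+,\qquad H_n\cap\sF^+=F_n[s]+(s-l/m)F^+[s].
\]
So on each graded piece of the $\sN$-stable flag
\[
0\subset\sF_{l-1}\cap\sF_l\subset\sF_l\subset\sF^+\subset\sH
\]
the lattices induced by $H_{l-1}$ and $H_l$ are proportional. For $e\in\Lambda_{l-1}$ and $e'\in\Lambda_l$ the trace of $ee'$ is then a polynomial. By self-duality $\Lambda_{l-1}=\Lambda_l$. This common lattice $\Lambda$ is normalized by $\tau$.

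Let $\mathcal O_\infty\subset\Qb(s)$ be the local ring at infinity, and let $H_\infty\subset\sH$ be the $\mathcal O_\infty$-span of the regular forms on $X^*$. It is stable under $\tau^{\pm1}$. It is also finitely generated: by~\eqref{local}, a pole of high order in $S$ can be lowered by subtracting an $\mathcal O_\infty$-multiple of a form $s^{-1}\nabla f$. Consequently
\[
U=\{e\in\Lambda:\ eH_\infty\subset s^nH_\infty\}
\]
is a finite-dimensional $\Qb$-space on which $\tau$ acts by conjugation. For large $n$ it spans $\sN$.

If $i\ne j$, an eigenvector in $U\cap\sN_{ij}$ contradicts Lemma~\ref{simple}(b) and~\eqref{distinct}. If $i=j$, the same two facts show that the action on $U$ is unipotent and that the $\tau$-invariants of $\sN$ are constants. Every polynomial has the form $Q(s+1)-Q(s)$. So if $\tau e\tau^{-1}-e\in\Qb[s]$, then $e\in\Qb[s]$. By induction $U\subset\Qb[s]$, which proves (a).

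(b) The intersection is $\tau$-stable. If it is non-zero, it contains $\ve\sH$ by Lemma~\ref{simple}(a), and then~\eqref{hodge} gives $\ve H^1(\mathcal O(\Delta_l))=0$ for all $l$. Let $r$ be the rank of $V$, and give $s$ a real value between $l/m$ and $(l+1)/m$. On the bundle $\ve t_*\mathcal O(\Delta_l)$ the connection $\nabla$ has logarithmic poles, and the eigenvalues of its residues lie in $[0,1)$. By the residue theorem and Riemann--Roch, $\dim\ve H^1(\mathcal O(\Delta_l))$ is the sum of all these eigenvalues minus $r$. The $2r$ eigenvalues at $0$ and $\infty$ are fractional parts $\{\pm s+\alpha\}$, so each has mean $\frac12$ for $0<s<1$. The mean of the dimension is thus the sum of the eigenvalues at points of $\Gm$. This is positive because $V$ is ramified, a contradiction.
\end{proof}

\section{Reduction modulo $p$}\label{sec:modp}

Given a prime $p$, we call an integer $l'$ a \emph{successor} of $l$ if $pl\le l'<p(l+1)$. A \emph{chain} is a sequence $l_0,l_1,\dots,l_n$ in which each term is a successor of the previous one. A real number $s$ \emph{realizes} the chain if $l_e=\lfloor mp^es\rfloor$ for all $e$. This holds as soon as it holds for $e=n$.

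\begin{lemma}\label{digits}
Fix a number field $k$ and positive integers $m,n,p_0$. Let $s_0$ have a sufficiently large denominator $N$, and let $\sS$ be the set of rational $s$ for which $e^{2\pi is}$ is conjugate to $e^{2\pi is_0}$ over $k$. Then there is a prime $p>p_0$, prime to $N$ and completely split in $k$, such that every chain $l_0,\dots,l_n$ is realized by some $s\in\sS$.
\end{lemma}

\begin{proof}
By Chebotarev's theorem the product of the split primes up to $x$ grows exponentially in $x$. So we can take $p=O(\log N)$. Suppose that $k\cap\Q^{\rm ab}\subset\Q(\mu_{m_0})$. Then $\sS$ contains all $b/N$ with $(b,N)=1$ and $b\equiv Ns_0\pmod{(N,m_0)}$. By inclusion and exclusion, an interval of length $1/(mp^n)$ contains at least $\#(\Z/N)^\times/(m_0mp^n)-N^{o(1)}$ of these numbers. This is positive for large $N$.
\end{proof}

Let $s$ have denominator $N>m$, and let $Y\to X$ be the smooth projective cover $u^N=t$, possibly disconnected. Let $J$ be its Jacobian and $S_Y,D_Y$ the preimages of $S,D$. The group $G\times\mu_N$ acts on $Y$. Denote by $H(s)$ the specialization at $s$ of $H_l$, where $l=\lfloor ms\rfloor$. Multiplication by $t^s=u^{Ns}$ identifies~\eqref{complex} with an eigencomponent of the de Rham complex of $Y$ with logarithmic poles along $S_Y+D_Y$. This component has no poles along $S_Y$, because $s\ord_Pt\notin\Z$. So $H(s)$ is an eigenspace of $\mu_N$ in $H^1_{dR}(Y\setminus D_Y)$, with Hodge filtration $F_l$.

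\begin{proposition}\label{geometric}
For almost all rational $s$ the following holds.
\begin{enumerate}
\item[(a)] Let $D=\emptyset$ and let the $\ve_i$ be as in Theorem~\ref{basic}. The maps $\ve_iH(s)\to\ve_jH(s)$ induced by $\End(J)\otimes\Qb$ are scalars if $i=j$ and zero otherwise.
\item[(b)] Let $\ve$ be ramified. The span of the forms $d\log v$, for rational functions $v$ on $Y$ with divisor supported on $D_Y$, has no component in $\ve H(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both parts together. In case (a) put $T(s)=\Hom(\ve_iH(s),\ve_jH(s))$, and let $T^0(s)$ consist of the maps preserving the Hodge filtration. In case (b) put $T(s)=\ve H(s)$ and $T^0(s)=\ve F_l$. Let $L(s)\subset T^0(s)$ be the space in question. Since $\End(J)\otimes\Qb$ is semisimple, exchanging $i$ and $j$ does not change $\dim L(s)$. So for $i\ne j$ we may assume that $\sN_{ij}=0$. We must show that $\dim L(s)\le\delta$, where $\delta=1$ in case (a) with $i=j$, and $\delta=0$ otherwise.

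Let $k$ be a number field over which $X$, $t$, the action of $G$, the idempotents and the points of $S\cup D$ are defined. Then $H(s)$ is defined over $k$. So is $L(s)$, since the Galois group permutes the endomorphisms and the forms $d\log v$. The space $\End(J)\otimes\Qb$ acts faithfully on cohomology, and $d\log v$ is determined by its residues. Hence $\dim L(s)$ is the dimension of a piece, cut out by idempotents, of the extension to $\Qb$ of a rational vector space. Conjugating the coefficients of the idempotents over $k$, we see that $\dim L(s)$ is constant on each set $\sS$ of Lemma~\ref{digits}.

Take a large prime $p$ as in that lemma, with $n=\dim T(s)+1$; this number does not depend on $s$. Embed $k$ in $\Q_p$. Then $(X,S\cup D)$ has good reduction, $t$ is a unit outside $S$, and the idempotents are $p$-integral. As $p\nmid N$, the pair $(Y,S_Y\cup D_Y)$ also has good reduction. The spaces $H(s)$ and $T(s)$ acquire $\Z_p$-lattices. Let $\bar L(s)$ be the reduction of the lattice of integral elements of $L(s)\otimes_k\Q_p$. It has the same dimension as $L(s)$.

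\smallskip
\emph{The filtrations modulo $p$.} Let $\bar H_l$ be the first hypercohomology of~\eqref{complex} over $\F_p$ at $s=0$, and define $\bar T^0_l\subset\bar T_l$ accordingly. These are the reductions of $H(s)$ and $T^0(s)\subset T(s)$ whenever $s\in p\Z_p$ and $l=\lfloor ms\rfloor$. By~\eqref{quotient}, the spaces $\bar H_{l'-1}$ and $\bar H_{l'}$ are canonically isomorphic if $p\nmid l'$. So the $\bar T_{l'}$ for all successors $l'$ of a given $l$ are identified. We claim that
\begin{equation}\label{small}
\dim\bigcap_{pl\le l'<p(l+1)}\bar T^0_{l'}\le\delta .
\end{equation}
By Proposition~\ref{moving}, the corresponding intersection over $k(s)$, taken over all indices, has dimension at most $\delta$. Finitely many indices suffice, and after applying a power of $\tau$ they lie in a fixed range $0\le l'<B$. The bound means that a certain minor is non-zero. So there is a non-zero polynomial $Q$, independent of $p$, such that for large $p$ the bound holds over $\F_p$ at every $s$ with $Q(s)\ne0$. Multiplication by $t^a$ identifies the complex of index $l'+ma$ at $s=0$ with that of index $l'$ at $s=-a$. For large $p$ there are more than $\deg Q$ consecutive integers $a$ such that $ma,\dots,ma+B-1$ are successors of $l$. One of them has $Q(-a)\ne0$ in $\F_p$, which proves~\eqref{small}.

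\smallskip
\emph{The action of Frobenius.} Let $H$ be the first logarithmic de Rham cohomology of $Y$ over $\Z_p$, with Hodge filtration $F$ and crystalline Frobenius $\varphi$. Recall that $\varphi(F)\subset pH$ and that $\varphi/p$ and $\varphi$ induce an isomorphism
\[
\psi\colon (F\oplus H/F)\otimes\F_p\longrightarrow H\otimes\F_p ,
\]
see~\cite{Ma} and~\cite[\S2 and \S4.2]{DI}. It is computed from local liftings $\mathrm{Fr}_a$ of Frobenius compatible with the divisor. A cocycle of functions $(g_{ab})$ goes to $(g_{ab}^p)$. A form $\eta$ goes to the cocycle $(p^{-1}\mathrm{Fr}_a^*\eta,\,h_{ab}(\eta))$, where $h_{ab}$ is the $p$-linear map on forms defined by the derivation $(\mathrm{Fr}_b^*-\mathrm{Fr}_a^*)/p$.

Liftings chosen on $X$ extend to $Y$ by $u\mapsto u^p(\mathrm{Fr}_a^*t/t^p)^{1/N}$. Thus $\varphi$ maps $H(s)$ to $H(ps)$. The operations defining $\psi$ are all $p$-linear. They turn the factor $t^s$ into $t^{ps}$ and act on the remaining factor by formulas on $X$ in which $s$ does not occur. The result is a cocycle of the complex for the divisor $p\Delta_l$, and $p\Delta_l\le\Delta_{l'}$ for every successor $l'$. So $\psi$ is given by isomorphisms
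\[
\psi_l\colon\operatorname{gr}\bar H_l\longrightarrow\bar H_{l'}
\]
which depend only on $l$ and are compatible with the identification of the $\bar H_{l'}$.

Put $\Psi(e)=\varphi e\varphi^{-1}$ in case (a) and $\Psi=\varphi/p$ in case (b). This operator sends integral elements of $T^0(s)$ to integral elements of $T(ps)$; in case (a) the reason is that $H=\varphi(H+p^{-1}F)$. For $s\in p\Z_p$ its reduction is a linear map $\Psi_l\colon\bar T_l^0\to\bar T_{l'}$ depending only on $l$. Explicitly, it is $e\mapsto\psi_l\circ\operatorname{gr}e\circ\psi_l^{-1}$ in case (a) and the restriction of $\psi_l$ in case (b).

By good reduction, all endomorphisms of $J$ and all forms $d\log v$ are defined over a finite unramified extension of $\Q_p$. Let $\sigma$ be its Frobenius automorphism. The endomorphisms commute with $\varphi\otimes\sigma$, and $(\varphi\otimes\sigma)\,d\log v=p\,d\log v$. In both cases $\Psi$ permutes these elements as $\sigma^{-1}$ does. So $\Psi$ has finite order on their span, and it acts bijectively on the lattice of integral elements. We conclude that $\dim L(ps)=\dim L(s)$ and
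\begin{equation}\label{step}
\bar L(ps)=\Psi_l\bigl(\bar L(s)\bigr)\qquad\text{for }s\in p\Z_p,\ l=\lfloor ms\rfloor .
\end{equation}

\smallskip
\emph{The choice of digits.} Put $l_0=l_1=0$ and $K_1=\bar T^0_{0}$. Given $l_e$ and $K_e\subset\bar T^0_{l_e}$, choose a successor $l_{e+1}$ for which
\[
K_{e+1}=\Psi_{l_e}(K_e)\cap\bar T^0_{l_{e+1}}
\]
has the least dimension. By~\eqref{small}, $\dim K_{e+1}<\dim K_e$ as long as $\dim K_e>\delta$. Hence $\dim K_n\le\delta$. This chain was built without reference to $s$, and some $s\in\sS$ realizes it. Induction with~\eqref{step} gives $\bar L(p^es)\subset K_e$ for $1\le e\le n$. Therefore $\dim L(s)\le\delta$ for this $s$, and so for all $s\in\sS$.
\end{proof}

The transcendence input is the following form of W\"ustholz's theorem~\cite[Theorem~9.7]{HW}. \emph{Let $M$ be a 1-motive over $\Qb$. If an algebraic de Rham class $\eta$ has period zero on a rational homology class $\xi$, then $\xi$ lies in a submotive on which $\eta$ vanishes.}

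Let $\sA$ be the $\Qb$-algebra spanned by the Mumford--Tate group of $M$ acting on homology. It preserves all submotives of powers of $M$. Applying the theorem to such a power, we get
\begin{equation}\label{wustholz}
\sum\langle\eta_a,\xi_a\rangle=0\quad\Longrightarrow\quad\sum\langle\eta_a,g\xi_a\rangle=0\quad\text{for all }g\in\sA .
\end{equation}
Here the $\xi_a$ may have algebraic coefficients, since these can be moved to the $\eta_a$.

\begin{proof}[Proof of Theorem~\ref{basic}]
Let $J_D$ be the generalized Jacobian of line bundles on $Y$ trivialized along $D_Y$. At each $P\in D_Y$ choose a local parameter $w_P$, some power of which is $1-t/t(P)$. Trivialize $\mathcal O(P)$ by $w_P^{-1}$ at $P$ and by $1$ at the other points of $D_Y$. This defines a 1-motive $M=[\operatorname{Div}^0(D_Y)\to J_D]$. The $w_P$ are unique up to roots of unity, so $G\times\mu_N$ acts on $M$ up to isogeny. Writing $M$ also for its homology with coefficients in $\Qb$, we have
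\[
W_{-1}M=H_1(Y\setminus D_Y),\qquad M/W_{-2}M=H_1(Y,D_Y).
\]
The forms $t^s\omega_{ij}$ have no residues on $S_Y$, so they define de Rham classes of $M$. Modulo $\Qb\pi$ their periods are our regularized integrals. Indeed, the trivialized bundle $\mathcal O(P)$ is the limit as $P'\to P$ of $\mathcal O(P')$ trivialized at $P$ by the constant $-1/w_P(P')$.

Let $M_i\subset M$ be the part dual to the component $(\ve_i,s)$, and put $A_i=\operatorname{gr}^W_{-1}M_i$. By Proposition~\ref{geometric}(a) and semisimplicity, the $A_i$ are simple and pairwise non-isomorphic $\sA$-modules. By Abel's theorem, morphisms of Hodge structures $\Q(0)\to H_1(Y,D_Y)$ and $H_1(Y\setminus D_Y)\to\Q(1)$ both correspond to rational multiples of principal divisors supported on $D_Y$. These divisors form a rational, hence self-dual, representation of $G\times\mu_N$. So Proposition~\ref{geometric}(b) shows that
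\begin{equation}\label{nonsplit}
\text{$W_{-1}M_i$ has no quotient $\Qb(1)$, and $M_i/W_{-2}M_i$ has no submodule $\Qb(0)$.}
\end{equation}

For almost all $s$ the $\omega_{ij}$ remain independent in $H(s)$, that is, as functionals on $W_{-1}M_i$. Likewise the $\gamma_{i\nu}$ remain independent in $M_i/W_{-2}M_i$, which is the specialization of $\ve_i\sB$ at $z=e^{2\pi is}$. A linear relation modulo $\sL$ can be written as
\[
\sum_{i,j}\langle t^s\omega_{ij},\xi_{ij}\rangle\in\sL ,
\]
where $\xi_{ij}\in M_i$ lifts a $\Qb$-linear combination of the $\gamma_{i\nu}$. We have to show that $\xi_{ij}\in W_{-2}M_i$. An element of $\sL$ is a period of a 1-motive $M'$ without abelian part. We use~\eqref{wustholz} for $M\oplus M'$.

Fix $i$, and let $e\in\sA$ be a primitive idempotent which does not kill $A_i$. Its rank on any module is the multiplicity of $A_i$ as a composition factor. So it kills $M'$ and all $M_{i'}$ with $i'\ne i$, and on $M_i$ it has the form $\xi\mapsto\lambda(\xi)v$. Here $v\in W_{-1}M_i$, and $\lambda$ vanishes on $W_{-2}M_i$.

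The quotient $W_{-1}M_i/\sA v$ is killed by $e$. It is therefore a sum of copies of $\Qb(1)$, and vanishes by~\eqref{nonsplit}. Dually, $\lambda\sA$ is the whole dual space of $M_i/W_{-2}M_i$. Taking $g=g_1eg_2$ in~\eqref{wustholz}, we obtain
\[
\sum_j\lambda'(\xi_{ij})\,\langle t^s\omega_{ij},v'\rangle=0
\]
for all $v'\in W_{-1}M_i$ and all functionals $\lambda'$ on $M_i/W_{-2}M_i$. The independence of the forms gives $\lambda'(\xi_{ij})=0$, as required.
\end{proof}

In the unramified case the same choice of digits can be carried out with explicit formulas.

\begin{proof}[Proof of Theorem~\ref{lerch}]
Let $m$ now be a common denominator of the $\alpha_\nu$, and let $k$ be a number field containing $\mu_m$ and the $c_\nu$. Let $s_0$ have a large denominator $N$, and put $n=mN$. For $x\in\frac1n\Z\setminus\Z$ define
\[
\kappa(c,x)=-\sum_{y^n=c}y^{-nx}\otimes(1-y)\ \in\ \Qb\otimes_\Z\Qb^\times ,
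\]
where $1-y$ is replaced by $1/n$ if $y=1$. Expanding the logarithm shows that $\Phi(c,x)\equiv\log\kappa(c,x)$ modulo $\Qb+\Qb\pi$ when $0<x<1$. Under $x\mapsto x+1$ both sides are divided by $c$ modulo $\Qb$, so this holds for all $x$. Baker's theorem~\cite{Ba} says that $\Q$-linearly independent logarithms of algebraic numbers, together with $1$, are linearly independent over $\Qb$. So it suffices to show that the space
\[
R(\mathbf x)=\Bigl\{\beta\in\Qb^r:\ \sum\beta_\nu\kappa(c_\nu,x_\nu)=0\Bigr\}
\]
is zero for $x_\nu=s_0+\alpha_\nu$.

Let $\sigma\in\operatorname{Gal}(\Qb/k)$ act on $\mu_n$ as the $b$-th power, so that $b\equiv1\pmod m$. For $c\in k^\times$ the element $\kappa(c,x)$ is fixed by $\sigma\otimes\sigma$. Hence $R(\mathbf x)$ is defined over $k$. Also
\[
(\sigma\otimes1)\,\kappa(c,x)=\theta^{-nx}\kappa(c,bx),
\]
where $\theta=\sigma(y)/y^b$ does not depend on the root $y$. So for $x_\nu=s+\alpha_\nu$ the dimension of $R(\mathbf x)$ is the same for all $s\in\sS$.

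Take $p$ as in Lemma~\ref{digits} for chains $l_0,\dots,l_r$. We require that $p>2m(r+1)$ and that the distinct numbers among $1,c_1,\dots,c_r$ be units which are distinct modulo $p$. If $\sigma$ is a Frobenius element and $b=p$, then $\theta\equiv1\pmod p$. Thus the reduction $\bar R(\mathbf x)\subset\F_p^r$ of the lattice of integral relations satisfies $\bar R(p\mathbf x)=\bar R(\mathbf x)$.

Let $g(c,x)$ be the reduction modulo $p$ of $p^{-1}\log_p\kappa(c,x)$. Then $\bar R(\mathbf x)$ is orthogonal to $\mathbf g(\mathbf x)=(g(c_\nu,x_\nu))_\nu$. We claim that $g(c,x)$ depends on $x$ only through $j=\lfloor px\rfloor$, and that its values $g_j$ satisfy
\begin{equation}\label{difference}
g_j-g_{j-1}=c^{-j}/j\qquad\text{for }p\nmid j .
\end{equation}
Write $c=c^p(1+pq)$. The map $y\mapsto y'=y^p(1+pq)^{1/n}$ permutes the roots of $y^n=c$. From $(1-y)^p\equiv1-y^p-p\sum_{0<a<p}y^a/a\pmod{p^2}$ we get, for $y\ne1$,
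\[
p^{-1}\log_p(1-y')\equiv\frac{\sum_{0<a<p}y^a/a-qy^p/n}{1-y^p}\pmod p .
\]
For $c\ne1$, multiply the numerator and denominator by $1+y^p+\dots+y^{p(n-1)}$ and sum over $y$ with weight $-y^{-pnx}$. This gives
\[
g(c,x)=-\frac1{1-c^p}\sum_{a=-j}^{p-1-j}v(a)\,c^a,\qquad
v(a)=\begin{cases}1/a,&p\nmid a,\\-q,&p\mid a,\end{cases}
\]
and the claim follows. For $c=1$ we do the same summation with $q=0$ and an indeterminate $c$, and then let $c\to1$. For the root $y$ tending to $1$, the fraction above has a pole of order less than $p$, while $y^{-pnx}-1$ vanishes to order at least $p$. So this root does not contribute to differences $g(c,x)-g(c,x')$ in the limit. Nor does the term $y=1$ of $\kappa(1,x)$. This proves the claim for $c=1$.

Now take $x_\nu=s+\alpha_\nu$ and fix $e\ge1$. The vector $\mathbf g(p^{e-1}\mathbf x)$ depends only on $l_e=\lfloor mp^es\rfloor$. Compare two consecutive successors $l_e-1$ and $l_e$ of $l_{e-1}$. The $\nu$-th entry changes only if $j=l_e/m+p^e\alpha_\nu$ is an integer. In that case $p\nmid j$, and the change is $c_\nu^{-j}/j$ by~\eqref{difference}. The indices concerned have the same $\alpha_\nu$, hence the same $j$ and distinct $c_\nu$. For each value of $\alpha_\nu$, at least $r$ consecutive values of $j$ occur. By Vandermonde's determinant, the vectors attached to the successors of any $l_{e-1}$ span $\F_p^r$.

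We can therefore build a chain $l_0,\dots,l_r$ whose $r$ vectors are linearly independent. For $s\in\sS$ realizing this chain, the space $\bar R(\mathbf x)=\bar R(p^{e-1}\mathbf x)$ is orthogonal to all of them, so it is zero.
\end{proof}

\end{document}
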